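# Deterministic Service Minimizes Waiting Time, Queue Length, and Delay in M/G/k Queues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the M/G/$k$ queue, in which Poisson arrivals are served in order of arrival by $k$ identical servers. With one server, it is classical that constant service times minimize the waiting time among all service distributions of a given mean. With several servers this fails for general arrivals, and the Poisson case has remained open. We prove that, for every number of servers and every stable load, constant service minimizes the stationary waiting time, number of jobs, and delay in the increasing convex order. Only a finite mean is required of the service distribution. As a consequence, when the utilization is at most $(k-1)/k$, we determine the infimum of the mean waiting time over service distributions with a given mean and variance. In that range, this proves the lower bound conjectured by Gupta, Harchol-Balter, Dai, and Zwart. The proof uses a coupling and forward induction argument resembling one from age-of-information scheduling.

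## I. Introduction

Server farms, call centers, and multi-channel communication links are commonly modeled as M/G/$k$ queues. No general formula is known for the mean waiting time in this model, so these systems are dimensioned using bounds and approximations.

A natural benchmark is the M/D/$k$ queue, whose service times are constant and whose waiting time is known explicitly [1]. Let the mean service time be $1$ and the arrival rate be $\lambda<k$. Write $W_G$ for the stationary waiting time under service distribution $G$, and $W_D$ for that under constant service.

For $k=1$, the waiting time is convex in the service times, so Jensen's inequality shows that constant service is best [2]. For $k\ge2$ convexity is lost, and more regular service can increase waiting [3], [4]. For example, if three jobs arrive together at an empty two-server queue, the third waits $\min\{S_1,S_2\}$. The mean of this wait is *largest* for constant service. For Poisson arrivals, the results in light traffic [5], [6] and heavy traffic [7] favor constant service, but they do not cover a general fixed load. At a fixed load, the classical lower bounds are

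$$
\mathbb E[W_G]\ge \frac{\mathbb E(\mathrm{Poi}(\lambda)-k)^+}{\lambda},\qquad
\mathbb E[W_G]\ge\frac{(\lambda-k+1)^+(1+\sigma^2)}{2(k-\lambda)},\tag{1}
$$

where $\sigma^2$ is the variance of $G$. The first comes from the infinite-server queue, and the second from a single fast server [8]; see the survey [9]. More recent work gives upper bounds [10] and lower bounds for general scheduling policies [11].

A related problem is to find the best bound given two moments. Let $w(\sigma^2)$ be the infimum of $\mathbb E[W_G]$ over all $G$ with mean $1$ and variance $\sigma^2<\infty$. Gupta, Harchol-Balter, Dai, and Zwart [12], building on Daley [9], showed that

$$
w(\sigma^2)\le \mathbb E[W_D]+\frac{(\lambda-k+1)^+\sigma^2}{2(k-\lambda)},\tag{2}
$$

and conjectured that equality holds; see also [13]. For $\lambda\le k-1$, the missing direction is exactly the inequality $\mathbb E[W_G]\ge\mathbb E[W_D]$.

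This paper addresses two questions. Is constant service optimal in the M/G/$k$ queue at every load? If so, is it optimal for more than the mean? Our contributions are as follows:

- We prove that, for all $k$, all $\lambda<k$, and all $G$, the stationary waiting time and number of jobs in the M/D/$k$ queue are smaller, in the increasing convex order, than those in the M/G/$k$ queue (Theorem 1). Hence constant service minimizes every moment of order at least one of the waiting time, the queue length, and the delay (Corollary 8). We are not aware of an earlier proof, even for the mean.
- We prove that equality holds in (2) for every $\sigma^2$ whenever $\lambda\le k-1$ (Theorem 9). We do not determine $w(\sigma^2)$ for $k-1<\lambda<k$.

Our coupling step resembles the method of Bedewy, Sun, and Shroff [14]. To compare two multi-server update systems, they fix arbitrary arrival times, couple the services of packets of equal rank, and show by forward induction that each type of event preserves an order between the states. The three-job example rules out such a direct comparison of M/G/$k$ with M/D/$k$. We instead (i) run an induction over rounds of an auxiliary system, (ii) couple four copies of that system, and (iii) use the Poisson assumption only afterwards, in an interpolation.

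Several ideas are borrowed. Four-process couplings come from the theory of stochastic and directional convexity [15]. The auxiliary system is motivated by Reed's representation of the many-server queue through an infinite-server queue [16]. The interpolation is a Poisson analogue of Slepian's method [17] and uses a standard perturbation formula [18, Ch. 19].

## II. Model and Formulation

### A. Notations and Definitions

We write $a\wedge b=\min\{a,b\}$, $a\vee b=\max\{a,b\}$, and $a^+=a\vee0$. Inequalities between functions are pointwise. The $r$-th unit vector is $\mathbf e_r$, and $\mathrm{Poi}(a)$ is a Poisson random variable with mean $a$. Let $\theta_u$ be the indicator function of $[u,\infty)$, with $\theta_{-\infty}\equiv1$ and $\theta_{+\infty}\equiv0$.

**Definition 1. Increasing Convex Ordering:** [19] For non-negative random variables $X$ and $Y$, we write $X\le_{\rm icx}Y$ if $\mathbb E[p(X)]\le\mathbb E[p(Y)]$ for every non-decreasing convex function $p$. Infinite expectations are allowed.

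This is equivalent to $\mathbb E(X-x)^+\le\mathbb E(Y-x)^+$ for all $x\ge0$. For integer-valued variables, integer $x$ suffice.

**Definition 2. Counting Functions:** Let $\mathcal H$ be the set of bounded, non-decreasing, right-continuous functions from $\mathbb R$ to $\mathbb Z$. Every $h\in\mathcal H$ can be written as

$$
h=\kappa+\sum_{i=1}^n\theta_{p_i},\qquad \kappa\in\mathbb Z,\quad p_i\in[-\infty,+\infty].\tag{3}
$$

We call the $p_i$ the *points* of $h$.

Because infinite points are allowed, any finite collection of functions in $\mathcal H$ can be written with the same $\kappa$ and $n$. In such a representation, $f\le g$ if and only if, for each $i$, the $i$-th earliest point of $f$ is no earlier than the $i$-th earliest point of $g$.

### B. Queueing System Model

There are $k$ identical servers and an infinite buffer. Jobs arrive according to a Poisson process of rate $\lambda\in(0,k)$. The service times $S_i$ are i.i.d. and independent of the arrivals. Their distribution $G$ is supported on $[0,\infty)$ and has mean $1$. We write $S$ for a generic service time.

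### C. Scheduling Policy

Service is First-Come First-Served (FCFS). Job $i$ arrives at time $a_i$, begins service at time $b_i$, and completes at time $c_i=b_i+S_i$. In a system that starts empty,

$$
b_i=a_i\vee\big(\text{the $k$-th largest of }c_1,\dots,c_{i-1}\big),\tag{4}
$$

with $b_i=a_i$ for $i\le k$. Thus $b_i$ is non-decreasing in $S_1,\dots,S_{i-1}$ and does not depend on the other service times. Adding earlier jobs can only increase $b_i$.

Let $A$, $B$, and $C$ be the counting functions of the $a_i$, $b_i$, and $c_i$. The number of busy servers is $B-C=(A-C)\wedge k$, so

$$
B=A\wedge(C+k).\tag{5}
$$

The stationary queue is the monotone limit, as $L\to\infty$, of the queue started empty at time $-L$ [20, Ch. XII].

### D. Performance Metric

In the stationary queue, let $W_G$ be the waiting time $b_i-a_i$ of a typical job, and let $T_G$ be its delay $c_i-a_i$. Let $N_G$ be the number of jobs present at a fixed time, and let $Q_G=(N_G-k)^+$ be the queue length. The subscript $D$ refers to the case $S\equiv1$.

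We measure performance by the expectation of a non-decreasing convex penalty of one of these variables. Examples include:

- *Moments:* $\mathbb E[W^j]$ for $j\ge1$.
- *Mean excess over a deadline $x$:* $\mathbb E(W-x)^+$.
- *Exponential penalties:* $\mathbb E[e^{\alpha W}]$ for $\alpha>0$.

## III. Optimality Analysis

The main result of the paper is the following.

**Theorem 1.** For all $k\ge1$, all $\lambda\in(0,k)$, and all service distributions $G$ with mean $1$,

$$
W_D\le_{\rm icx}W_G\qquad\text{and}\qquad N_D\le_{\rm icx}N_G.\tag{6}
$$

The proof uses an auxiliary system that iterates (5), drawing new service times in every round. For $h$ as in (3), define its *random delay* by

$$
Rh=\kappa+\sum_{i=1}^n\theta_{p_i+S_i'},
$$

where the $S_i'$ are fresh i.i.d. samples from $G$. The law of $Rh$ does not depend on the representation of $h$.

Fix $x\ge0$ and $\ell\in\mathbb Z$. Set $\varphi(v)=(v-\ell)^+$ and $m=\lfloor x\rfloor+1$, and fix an integer $J\ge m$.

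> **Algorithm 1: The auxiliary system.**
>
> Input: $A\in\mathcal H$, $\mathbf z=(z_1,\dots,z_J)\in\mathbb Z_{\ge0}^J$, and $y\in\mathbb Z$.
>
> Set $h_0:=A$. For $r=1,\dots,J$:
>
> 1. *Delay step:* set $d_r:=Rh_{r-1}+k-z_r$.
> 2. *Gate step:* set $h_r:=A\wedge d_r$ if $r\le J-m$, and $h_r:=d_r$ otherwise.
>
> The cost is $\varphi(y-h_J(0))$.

One can think of $z_r$ as the number of servers withdrawn during round $r$.

**Definition 3.** The state of the auxiliary system is $d_r$ after the $r$-th delay step and $h_r$ after the $r$-th gate step. Let $U_r(d;A,y)$ and $V_r(h;A,y)$ be the expected costs when the algorithm is continued from $d_r=d$ and from $h_r=h$, respectively. We suppress their dependence on $\mathbf z$. The expected cost of the whole algorithm is

$$
\Phi(A,\mathbf z,y)=V_0(A;A,y).
$$

Adding the same integer to the state, to $A$, and to $y$ leaves $U_r$ and $V_r$ unchanged.

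The next lemma is the heart of the proof. It says that one extra job, integrated over its arrival time, costs at least as much as one withdrawn server, summed over the rounds. It holds for arbitrary arrival times.

**Lemma 2.** Suppose that $S\le\beta$ almost surely and $L\ge J\beta$. Then, for all $A$, $\mathbf z$, and $y$,

$$
\int_{-L}^0\big[\Phi(A+\theta_u,\mathbf z,y+1)-\Phi(A,\mathbf z,y)\big]\,du\ \ge\ \sum_{r=1}^J\Delta_r,\tag{7}
$$

where $\Delta_r=\Phi(A,\mathbf z+\mathbf e_r,y)-\Phi(A,\mathbf z,y)$.

To prove Lemma 2, we couple four copies of the auxiliary system and propagate the following relation by forward induction.

**Definition 4.** For $f,f',g,g'\in\mathcal H$ and $u\in[-\infty,\infty)$, we write $(f,f')\preceq_u(g,g')$ if

$$
f\le g,\qquad f\le g',\qquad f+f'\le g+g',\tag{8}
$$

and

$$
f=g'\quad\text{and}\quad f'=g\qquad\text{on }(-\infty,u).\tag{9}
$$

Condition (9) is empty when $u=-\infty$.

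Both steps of Algorithm 1 preserve this relation.

**Lemma 3.** If $(f,f')\preceq_u(g,g')$, then the four random delays can be coupled so that $(Rf,Rf')\preceq_u(Rg,Rg')$ almost surely.

*Proof.* See Appendix A. ∎

**Lemma 4.** Let $A',A\in\mathcal H$ satisfy $A'\le A$ and $A'(t)=A(t)$ for all $t\ge u$. If $(f,f')\preceq_u(g,g')$, then

$$
(A'\wedge f,\ A\wedge f')\preceq_u(A\wedge g,\ A'\wedge g').
$$

*Proof.* See Appendix B. ∎

Induction over the rounds now gives the following properties of the costs.

**Lemma 5.** Fix $\mathbf z$, $y$, and a round $r$.

(a) Under the hypotheses of Lemma 4,

$$
U_r(f;A',y)+U_r(f';A,y)\ \ge\ U_r(g;A,y)+U_r(g';A',y).
$$

(b) The functions $U_r$ and $V_r$, including $V_0$, are non-increasing in the state. If $A\le\tilde A$, the runs of Algorithm 1 with inputs $A$ and $\tilde A$ can be coupled so that $h_J\le\tilde h_J$.

(c) If $S\le\beta$ almost surely, $f\le g$, and $f=g$ on $[-(J-r)\beta,0]$, then $U_r(f;A,y)=U_r(g;A,y)$.

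*Proof.* See Appendix C. ∎

*Proof of Lemma 2.* Let $d_r$ and $h_r$ be the states of the run with input $(A,\mathbf z,y)$. For $u\in[-L,0]$ and $0\le r\le J$, define

$$
H_r(u)=\mathbb E\big[V_r(h_r+\theta_u;\,A+\theta_u,\,y+1)\big].
$$

This is the expected cost when the extra job is introduced only after round $r$. Since $h_0=A$ and $\theta_u(0)=1$,

$$
H_0(u)=\Phi(A+\theta_u,\mathbf z,y+1),\qquad H_J(u)=\Phi(A,\mathbf z,y).
$$

It therefore suffices to show that, for each $r\ge1$,

$$
\int_{-L}^0\big[H_{r-1}(u)-H_r(u)\big]\,du\ge\Delta_r.\tag{10}
$$

The $r$-th delay step turns $h_{r-1}+\theta_u$ into $d_r+\theta_{u+S}$, where $S$ is independent of $d_r$. With input $A+\theta_u$, the $r$-th gate step turns $d_r+\theta_u$ into $h_r+\theta_u$. Hence

$$
H_{r-1}(u)-H_r(u)=\mathbb E\big[U_r(d_r+\theta_{u+S};A+\theta_u,y+1)-U_r(d_r+\theta_u;A+\theta_u,y+1)\big].
$$

Put $A'=A-1+\theta_u$ and $d^v=d_r-1+\theta_v$. Subtracting $1$ from all three arguments gives

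$$
H_{r-1}(u)-H_r(u)=\mathbb E\big[U_r(d^{u+S};A',y)-U_r(d^u;A',y)\big].
$$

We have $A'\le A$, with equality on $[u,\infty)$. We also have $d^{u+S}\le d^u$, with equality on $(-\infty,u)$. It follows that $(d^{u+S},d^u)\preceq_u(d^{u+S},d^u)$. Applying Lemma 5(a) conditionally on $(d_r,S)$ yields

$$
H_{r-1}(u)-H_r(u)\ge\mathbb E[\omega(u+S)-\omega(u)],\qquad\text{where }\omega(v)=\mathbb E[U_r(d^v;A,y)].\tag{11}
$$

The function $\omega$ is bounded and non-decreasing, and it does not depend on $u$. By Lemma 5(c),

$$
\omega(v)=\begin{cases}\mathbb E[U_r(d_r-1;A,y)]=\Phi(A,\mathbf z+\mathbf e_r,y),& v>0,\\[2pt] \mathbb E[U_r(d_r;A,y)]=\Phi(A,\mathbf z,y),& v\le-(J-r)\beta.\end{cases}
$$

For $0\le s\le\beta$ we have $-L+s\le-(J-r)\beta$, and so

$$
\int_{-L}^0[\omega(u+s)-\omega(u)]\,du=\int_0^s\omega(v)\,dv-\int_{-L}^{-L+s}\omega(v)\,dv=s\Delta_r.
$$

Integrating (11) over $u$ and using $\mathbb E[S]=1$ proves (10). ∎

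We next place the auxiliary system between the two queues. Define

$$
\Psi(A,\mathbf z)=\Phi(A,\mathbf z,A(-x)).
$$

**Lemma 6.** Consider an initially empty FCFS queue with finitely many fixed arrival times, counted by $A$. Then

$$
\mathbb E\big[\varphi(A(-x)-C(0)-k)\big]\ge\Psi(A,\mathbf 0).
$$

*Proof.* See Appendix D. ∎

Let $Z_1,Z_2,\dots$ be i.i.d. $\mathrm{Poi}(\lambda)$ variables, and let $Z_*\sim\mathrm{Poi}(\lambda(m-x))$ be independent of them. Set

$$
q_0=0,\qquad q_r=(q_{r-1}+Z_r-k)^+.\tag{12}
$$

Lemma 2 allows Poisson arrivals to be traded gradually for Poisson numbers of withdrawn servers, with the following result.

**Lemma 7.** Suppose that $S\le\beta$ almost surely and $L\ge J\beta$. If $A$ counts a Poisson process of rate $\lambda$ on $[-L,0]$, then

$$
\mathbb E[\Psi(A,\mathbf 0)]\ge\mathbb E[\varphi(q_{J-m}+Z_*-mk)].
$$

*Proof.* See Appendix E. ∎

*Proof of Theorem 1.* Suppose first that $S\le\beta$ almost surely. In the stationary queue, define

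$$
Y_G=\#\{i:a_i\le-x,\ c_i>0\}-\#\{i:a_i>-x,\ c_i\le0\}-k.
$$

If $A$, $B$, and $C$ are normalized by a common numbering of the jobs, then (5) holds and $Y_G=A(-x)-C(0)-k$. By (4), deleting the jobs that arrive before time $-L$ cannot increase $Y_G$. Lemma 6, applied conditionally on the arrivals in $[-L,0]$, and Lemma 7 therefore give

$$
\mathbb E[\varphi(Y_G)]\ge\mathbb E[\varphi(q_{J-m}+Z_*-mk)]\qquad\text{for every }J\ge m.\tag{13}
$$

In the M/D/$k$ queue we have $C(t)=B(t-1)$, so (5) becomes

$$
B(t)=A(t)\wedge(B(t-1)+k).\tag{14}
$$

The queue length $Q(t)=A(t)-B(t)$ thus satisfies

$$
Q(t)=\big(Q(t-1)+A(t)-A(t-1)-k\big)^+.
$$

This is the recursion (12), so the law of $q_r$ increases stochastically to that of $Q_D$. Letting $J\to\infty$ in (13), we obtain

$$
\mathbb E[\varphi(Y_G)]\ge\mathbb E[\varphi(Q_D+Z_*-mk)],\tag{15}
$$

where $Z_*$ is independent of $Q_D$.

*Number of jobs.* Take $x=0$, so that $m=1$ and $Y_G=N_G-k$. In the M/D/$k$ queue, the number of jobs present at time $0$ is $Q(-1)+A(0)-A(-1)$, which has the law of $Q_D+Z_*$. Since $\ell\in\mathbb Z$ is arbitrary, (15) gives $N_D\le_{\rm icx}N_G$.

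*Waiting time.* Take $\ell=0$ and any $x\ge0$. By (5) and the inequality $A(-x)\le A(0)$,

$$
Y_G^+=(A(-x)-B(0))^+.
$$

Under FCFS, this is the number of jobs with $a_i+x\le0<b_i$. Little's law, applied to the intervals $[a_i+x,b_i)$, gives

$$
\mathbb E[Y_G^+]=\lambda\,\mathbb E(W_G-x)^+.\tag{16}
$$

In the M/D/$k$ queue, iterating (14) gives

$$
B(0)=\min\Big\{\min_{0\le j<m}\big(A(-j)+jk\big),\ B(-m)+mk\Big\}.
$$

For $j<m$ we have $j\le x$, and hence $A(-j)+jk\ge A(-x)$. Therefore

$$
Y_D^+=\big(Q(-m)+A(-x)-A(-m)-mk\big)^+.
$$

The increment $A(-x)-A(-m)$ is independent of $Q(-m)$ and has the law of $Z_*$. So the right side of (15) equals $\mathbb E[Y_D^+]$. By (16), $\mathbb E(W_G-x)^+\ge\mathbb E(W_D-x)^+$. This proves (6) for bounded service times.

*Unbounded service times.* Replace each $S_i$ by $S_i\wedge\beta$, which has mean $\mu=\mu(\beta)\le1$. By (4), this cannot increase any waiting time or the number of jobs present. After a rescaling of time, the bounded case shows that the truncated queue dominates, in the sense of (6), the queue with constant service time $\mu$ and arrival rate $\lambda$.

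Iterating (4) and (5) shows that the stationary waiting time and number of jobs in the latter queue have the laws of

$$
\sup_{j\ge0}\,(j\mu-\tau_{jk})\qquad\text{and}\qquad k+\sup_{j\ge1}\big(A(0)-A(-j\mu)-jk\big).
$$

Here $\tau_n$ is the sum of the first $n$ terms of an i.i.d. sequence of exponential variables of rate $\lambda$. As $\beta\to\infty$, we have $\mu\uparrow1$, and both variables increase almost surely to their values at $\mu=1$. Monotone convergence gives (6). ∎

Theorem 1 shows that a single service distribution is optimal for all the penalties in Section II-D, whatever the load and the number of servers. It has the following consequence.

**Corollary 8.** Under the assumptions of Theorem 1, $Q_D\le_{\rm icx}Q_G$ and $T_D\le_{\rm icx}T_G$. Moreover,

$$
\mathbb E[W_G]\ \ge\ \frac1\lambda\sum_{j=1}^\infty\frac1j\,\mathbb E\big(\mathrm{Poi}(j\lambda)-jk\big)^+,\tag{17}
$$

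with equality for constant service.

*Proof.* The queue length is a non-decreasing convex function of the number of jobs, which gives the first ordering. A job's service time is independent of its waiting time, so Jensen's inequality gives

$$
T_G\ge_{\rm icx}W_G+1\ge_{\rm icx}W_D+1=T_D.
$$

Spitzer's identity [20, Ch. VIII] states that a random walk $(X_j)$ with $X_0=0$ and negative drift satisfies $\mathbb E[\sup_{j\ge0}X_j]=\sum_{j\ge1}\mathbb E[X_j^+]/j$. By (12), the sum in (17) is thus $\mathbb E[Q_D]=\lambda\mathbb E[W_D]$. ∎

The infinite-server bound in (1) is the first term of (17). We close this section with the two-moment problem.

**Theorem 9.** If $\lambda\le k-1$, then $w(\sigma^2)=\mathbb E[W_D]$ for every $\sigma^2\in[0,\infty)$.

*Proof.* Theorem 1 gives $w(\sigma^2)\ge\mathbb E[W_D]$. The reverse inequality is the published bound (2), whose last term vanishes for $\lambda\le k-1$. ∎

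## IV. Numerical Results

We illustrate the bounds for $k=2$ by evaluating closed formulas. The classical M/D/$k$ solution [1] gives

$$
\lambda\mathbb E[W_D]=\frac1{1+\eta}+\frac{\lambda^2-2}{2(2-\lambda)},
$$

where $\eta\in(0,1)$ solves $\eta=e^{-\lambda(1+\eta)/2}$. For exponential service, $\sigma^2=1$ and the mean waiting time is $\lambda^2/(4-\lambda^2)$.

| $\lambda$ | First bound in (1) | Second bound in (1), $\sigma^2=1$ | Bound (17) | Exponential service |
|---|---|---|---|---|
| 0.5 | 0.033 | 0 | 0.038 | 0.067 |
| 1.0 | 0.104 | 0 | 0.177 | 0.333 |
| 1.5 | 0.187 | 1.000 | 0.657 | 1.286 |
| 1.8 | 0.238 | 4.000 | 2.147 | 4.263 |

In the first two rows $\lambda\le k-1$. There (17) exceeds both classical bounds, and Theorem 9 shows that knowing the variance cannot improve it. In the last two rows, (17) is still the best bound that uses only the mean, but a bound that uses the variance can be larger.

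## V. Conclusion

We proved that constant service minimizes the waiting time, queue length, and delay of the M/G/$k$ queue in the increasing convex order, for all $k$ and all stable loads. This establishes the two-moment lower bound conjectured in [12] for utilizations up to $(k-1)/k$. Our argument does not determine the two-moment infimum at higher utilizations. It also does not compare two non-constant service distributions that are convexly ordered.

## Appendix A: Proof of Lemma 3

We will write $f,f',g,g'$ in the form (3), with a common $\kappa$ and $n$, and label their respective points $p_i,p_i',t_i,t_i'$ so that

$$
p_i\ge t_i\vee t_i'\qquad\text{and}\qquad p_i'\ge t_i\wedge t_i'\qquad\text{for all }i.\tag{18}
$$

*Step 1: Two intermediate functions.* Put $H=g+g'$, and define

$$
P'(t)=\min_{s\ge t}\,[H(s)-f(s)],\qquad P=H-P'.
$$

Both are bounded, integer-valued, right-continuous step functions, and $P'$ is non-decreasing.

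To see that $P$ is non-decreasing, let $t<t'$. For $s\in[t,t')$,

$$
H(s)-f(s)\ge H(t)-f(t')\ge P'(t')+H(t)-H(t').
$$

The same final bound holds for $s\ge t'$, because $H(t)\le H(t')$. Minimizing over $s\ge t$ gives $P(t)\le P(t')$. Thus $P,P'\in\mathcal H$.

Taking $s=t$ in the definition of $P'$ shows that $f\le P$. By (8), $H-f$ is at least each of the non-decreasing functions $f'$, $g$, and $g'$. The same is then true of $P'$. In summary,

$$
f\le P,\qquad f'\le P',\qquad P\le g\wedge g',\qquad P+P'=g+g'.\tag{19}
$$

*Step 2: Pairing the points of $g$ and $g'$.* Represent all six functions with the same $\kappa$ and $n$. We claim that the points of $g$ and $g'$ can be paired as $(t_i,t_i')$ so that the $t_i\vee t_i'$ are the points of $P$ and the $t_i\wedge t_i'$ are the points of $P'$.

We use induction on $n$, assuming only the last two relations in (19). The case $n=0$ is trivial. The last relation says that $P$ and $P'$ together have the same multiset of points as $g$ and $g'$ together.

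Let $t$ be the earliest point of $P$. By symmetry, we may assume that $t$ is a point of $g$. Let $t'$ be the earliest point of $g'$. Since $P\le g'$, we have $t'\le t$. We check that $t'$ is a point of $P'$.

- If $t'<t$, then $t'$ is not a point of $P$, so it is a point of $P'$.
- If $t'=t$, then $P\le g'$ implies that the multiplicity of $t$ in $P$ is at most its multiplicity in $g'$. Its multiplicity in $P'$ is then at least its multiplicity in $g$, which is positive.

Pair $t$ with $t'$. Remove $t$ from $P$ and $g$, and remove $t'$ from $P'$ and $g'$. The two sums remain equal, and $P-\theta_t\le g-\theta_t$. We also have $P-\theta_t\le g'-\theta_{t'}$. Indeed, before time $t$ the left side equals $\kappa$, and from time $t$ on both sides have been reduced by one. The induction hypothesis pairs the remaining points.

*Step 3: Coupling.* Match the points of $f$ to those of $P$ by rank, and the points of $f'$ to those of $P'$ by rank. By the first two relations in (19), the resulting labels satisfy (18). Hence, for every $i$,

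$$
\theta_{p_i}\le\theta_{t_i},\qquad\theta_{p_i}\le\theta_{t_i'},\qquad\theta_{p_i}+\theta_{p_i'}\le\theta_{t_i}+\theta_{t_i'}.
$$

By (9), the last two inequalities become equalities on $(-\infty,u)$ when summed over $i$. They must then be equalities there for each $i$. Thus $(\theta_{p_i},\theta_{p_i'})\preceq_u(\theta_{t_i},\theta_{t_i'})$ for every $i$.

Give the four points labeled $i$ the same service time $S_i'$, independently over $i$. Each of the four random delays then has the correct law. The relation $\preceq_u$ is preserved by a common shift to the right, by sums, and by adding a common constant. The lemma follows. ∎

## Appendix B: Proof of Lemma 4

Let $\psi$ be non-decreasing and concave. If real numbers $f,f',g,g'$ satisfy (8), then

$$
\psi(f)+\psi(f')\le\psi(f)+\psi(g+g'-f)\le\psi(g)+\psi(g').\tag{20}
$$

At a time $t\ge u$, all four values are transformed by the same map $\psi(v)=A(t)\wedge v$. By monotonicity and (20), the inequalities (8) are preserved.

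At a time $t<u$, (9) gives $A'\wedge f=A'\wedge g'$ and $A\wedge f'=A\wedge g$. This preserves (9) and the last two inequalities in (8). The first inequality holds because $A'\le A$ and $f\le g$. ∎

## Appendix C: Proof of Lemma 5

(a) Continue four copies of the algorithm from the states $d_r=f,f',g,g'$, with inputs $A',A,A,A'$, respectively. Couple each later delay step as in Lemma 3, conditionally on the current states. By Lemmas 3 and 4 and induction, the relation $\preceq_u$ holds after every step. In particular, the four final states satisfy (8) at time $0$. Apply (20) with $\psi(v)=-\varphi(y-v)$ and take expectations.

(b) Consider two copies with states $f\le g$, represented with a common $\kappa$ and $n$. Give points of equal rank the same service time. Then $Rf\le Rg$. Gate steps with ordered inputs also preserve the order. Both claims follow by induction, since the cost is non-increasing in $h_J(0)$.

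(c) Use the coupling in (b). Suppose that $f\le g$, with equality on $[-j\beta,0]$ for some $j\ge1$. The indicator functions of points of equal rank are ordered, and their sums agree on this interval. They therefore agree on it term by term. Since service times lie in $[0,\beta]$, it follows that $Rf=Rg$ on $[-(j-1)\beta,0]$. Gate steps preserve equality. After the remaining $J-r$ delay steps, the two states agree at time $0$, and so the costs are equal. ∎

## Appendix D: Proof of Lemma 6

Fix $\mathbf z=\mathbf 0$ and $y=A(-x)$, and omit $A$ and $y$ from the notation. We first show that resampling the service times cannot increase the cost:

$$
\mathbb E[U_r(C+k)]\ge\mathbb E[U_r(RB+k)]=\mathbb E[V_{r-1}(B)],\qquad 1\le r\le J.\tag{21}
$$

Let there be $n$ jobs, and let $(S_j')$ be an independent copy of $(S_j)$. With the $b_j$ always computed from the original service times, put

$$
C^{(i)}=\sum_{j\le i}\theta_{b_j+S_j'}+\sum_{j>i}\theta_{b_j+S_j}.
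$$

Then $C^{(0)}=C$, and $C^{(n)}$ has the law of $RB$. It suffices to compare $C^{(i-1)}$ with $C^{(i)}$.

Condition on all service times other than $S_i$ and $S_i'$. This fixes $b_i$. Let $K_s$ be the function

$$
k+\sum_{j<i}\theta_{b_j+S_j'}+\sum_{j>i}\theta_{b_j+S_j}
$$

obtained when $S_i=s$. By (4), $K_s$ is pointwise non-increasing in $s$. For $t\le s$, it follows that

$$
(\theta_{b_i+s}+K_s,\ \theta_{b_i+t}+K_t)\preceq_{-\infty}(\theta_{b_i+t}+K_s,\ \theta_{b_i+s}+K_t).
$$

Write $\xi(t,s)=U_r(\theta_{b_i+t}+K_s)$. Lemma 5(a), with $A'=A$, gives

$$
\xi(s,s)+\xi(t,t)\ge\xi(t,s)+\xi(s,t).
$$

This inequality is symmetric in $s$ and $t$, so it holds for all $s,t\ge0$. Substituting the i.i.d. pair $(S_i,S_i')$ and taking expectations yields $\mathbb E[\xi(S_i,S_i)]\ge\mathbb E[\xi(S_i',S_i)]$. That is,

$$
\mathbb E[U_r(C^{(i-1)}+k)]\ge\mathbb E[U_r(C^{(i)}+k)],
$$

which proves (21).

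By (5), a gate step sends $C+k$ either to $B$ or to $C+k\ge B$. Lemma 5(b) therefore gives $V_r(B)\ge U_r(C+k)$ for $r\ge1$. The last gate step leaves the state unchanged, so $U_J(C+k)=\varphi(A(-x)-C(0)-k)$. Combining these facts with (21) and $B\le A$, we obtain

$$
\begin{aligned}
\mathbb E[\varphi(A(-x)-C(0)-k)]&=\mathbb E[U_J(C+k)]\ge\dots\ge\mathbb E[U_1(C+k)]\\
&\ge\mathbb E[V_0(B)]\ge V_0(A)=\Psi(A,\mathbf 0).\qquad∎
\end{aligned}
$$

## Appendix E: Proof of Lemma 7

Set $\gamma_r=1$ for $r\le J-m$, $\gamma_r=0$ for $J-m<r<J$, and $\gamma_J=m-x$. We first show that, for every fixed $A\in\mathcal H$ and $\mathbf z$,

$$
\int_{-L}^0\big[\Psi(A+\theta_u,\mathbf z)-\Psi(A,\mathbf z)\big]\,du\ \ge\ \sum_{r=1}^J\gamma_r\big[\Psi(A,\mathbf z+\mathbf e_r)-\Psi(A,\mathbf z)\big].\tag{22}
$$

Let $y=A(-x)$, so that the brackets on the right are the $\Delta_r$ of Lemma 2. The last $m$ gate steps leave the state unchanged. Increasing $z_r$ by one in any of these rounds therefore lowers $h_J$ by exactly one, and so

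$$
\Delta_r=\Delta_J=\Phi(A,\mathbf z,y+1)-\Phi(A,\mathbf z,y),\qquad r>J-m.\tag{23}
$$

For $u\le-x$, we have $\Psi(A+\theta_u,\mathbf z)=\Phi(A+\theta_u,\mathbf z,y+1)$.

For $-x<u\le0$, we have instead $\Psi(A+\theta_u,\mathbf z)=\Phi(A+\theta_u,\mathbf z,y)$. By Lemma 5(b), the final state with input $A+\theta_u$ can be coupled to be at least the final state with input $A$. The increment $\varphi(y+1-v)-\varphi(y-v)$ is non-increasing in $v$. Together with (23), this gives

$$
\Psi(A+\theta_u,\mathbf z)\ge\Phi(A+\theta_u,\mathbf z,y+1)-\Delta_J.
$$

Since $\beta\ge\mathbb E[S]=1$, we have $L\ge J>x$. By Lemma 2, the left side of (22) is thus at least $\sum_r\Delta_r-x\Delta_J$. By (23), this equals $\sum_r\gamma_r\Delta_r$, which proves (22).

For $\alpha\in[0,1]$, let $A_\alpha$ count a Poisson process of rate $\alpha\lambda$ on $[-L,0]$, starting from zero. Independently, let $\mathbf Z_\alpha$ have independent coordinates with laws $\mathrm{Poi}((1-\alpha)\lambda\gamma_r)$. Define $F(\alpha)=\mathbb E[\Psi(A_\alpha,\mathbf Z_\alpha)]$, that is,

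$$
F(\alpha)=\sum_{n\ge0}\sum_{\mathbf z}e^{-\alpha\lambda L}\frac{(\alpha\lambda)^n}{n!}\,\mathbb P\{\mathbf Z_\alpha=\mathbf z\}\int_{[-L,0]^n}\Psi\Big(\sum_{i=1}^n\theta_{u_i},\mathbf z\Big)\,d\mathbf u.
$$

For these inputs $h_J\ge-\sum_rz_r$, so the integrand lies between $0$ and $n+|\ell|+\sum_rz_r$. The series and its termwise derivative therefore converge uniformly on $[0,1]$. Differentiating gives

$$
\begin{aligned}
F'(\alpha)=\lambda\,\mathbb E\Big[&\int_{-L}^0\big(\Psi(A_\alpha+\theta_u,\mathbf Z_\alpha)-\Psi(A_\alpha,\mathbf Z_\alpha)\big)\,du\\
&-\sum_{r=1}^J\gamma_r\big(\Psi(A_\alpha,\mathbf Z_\alpha+\mathbf e_r)-\Psi(A_\alpha,\mathbf Z_\alpha)\big)\Big].
\end{aligned}
$$

By (22), $F'(\alpha)\ge0$. Hence $F(1)\ge F(0)$, and $F(1)$ is the left side of the inequality in the lemma.

At $\alpha=0$ we have $A_0\equiv0$ and $y=0$, so every state is a constant function. During the first $J-m$ rounds, $-h_r$ follows the recursion (12). The last $m$ rounds add to it an independent variable distributed as $Z_*-mk$. Therefore $F(0)=\mathbb E[\varphi(q_{J-m}+Z_*-mk)]$, as required. ∎

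## References

[1] C. D. Crommelin, "Delay probability formulae when the holding times are constant," *Post Office Electr. Eng. J.*, vol. 25, 1932.

[2] D. Stoyan, *Comparison Methods for Queues and Other Stochastic Models*, D. J. Daley, Ed. Wiley, 1983.

[3] R. W. Wolff, "The effect of service time regularity on system performance," Report ORC 77-7, University of California, Berkeley, 1977.

[4] W. Whitt, "The effect of variability in the GI/G/s queue," *J. Appl. Probab.*, vol. 17, 1980.

[5] D. Y. Burman and D. R. Smith, "A light-traffic theorem for multi-server queues," *Math. Oper. Res.*, vol. 8, 1983.

[6] D. J. Daley and T. Rolski, "Some comparability results for waiting times in single- and many-server queues," *J. Appl. Probab.*, vol. 21, 1984.

[7] J. Köllerström, "Heavy traffic theory for queues with several servers. I," *J. Appl. Probab.*, vol. 11, 1974.

[8] S. L. Brumelle, "Some inequalities for parallel-server queues," *Oper. Res.*, vol. 19, 1971.

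[9] D. J. Daley, "Some results for the mean waiting-time and workload in GI/GI/k queues," in *Frontiers in Queueing*, J. H. Dshalalow, Ed. CRC Press, 1997.

[10] D. A. Goldberg and Y. Li, "Simple and explicit bounds for multi-server queues with $1/(1-\rho)$ scaling," arXiv:1706.04628.

[11] Z. Wang and I. Grosof, "Novel lower bounds on M/G/k scheduling," arXiv:2502.08804.

[12] V. Gupta, M. Harchol-Balter, J. G. Dai, and B. Zwart, "On the inapproximability of M/G/K: Why two moments of job size distribution are not enough," *Queueing Syst.*, vol. 64, pp. 5–48, 2010.

[13] V. Gupta and T. Osogami, "On Markov–Krein characterization of the mean waiting time in M/G/K and other queueing systems," *Queueing Syst.*, vol. 68, 2011.

[14] A. M. Bedewy, Y. Sun, and N. B. Shroff, "Optimizing data freshness, throughput, and delay in multi-server information-update systems," in *Proc. IEEE ISIT*, 2016.

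[15] M. Shaked and J. G. Shanthikumar, "Parametric stochastic convexity and concavity of stochastic processes," *Ann. Inst. Statist. Math.*, vol. 42, 1990.

[16] J. Reed, "The G/GI/N queue in the Halfin–Whitt regime," *Ann. Appl. Probab.*, vol. 19, 2009.

[17] D. Slepian, "The one-sided barrier problem for Gaussian noise," *Bell Syst. Tech. J.*, vol. 41, 1962.

[18] G. Last and M. Penrose, *Lectures on the Poisson Process*. Cambridge University Press, 2017.

[19] M. Shaked and J. G. Shanthikumar, *Stochastic Orders*. Springer, 2007.

[20] S. Asmussen, *Applied Probability and Queues*, 2nd ed. Springer, 2003.
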